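\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{claim}{Claim}
\newtheorem{cor}{Corollary}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}

\title{The sharp Bishop theorem for K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
On a K\"ahler surface whose Ricci curvature is at least that of $\mathbb{CP}^2$, we show that every geodesic ball has volume at most that of the ball of the same radius in $\mathbb{CP}^2$. Equality forces the two balls to be holomorphically isometric. There is no assumption on the cut locus or the topology of the ball. The comparison extends to symplectic four-manifolds with a compatible metric. The proof applies a Bochner type formula to the solution of an elliptic equation with a penalized gradient constraint.
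\end{abstract}
\maketitle

\section{\bf{Introduction}}

This paper is concerned with the K\"ahler form of Bishop's volume comparison theorem. The model in Bishop's theorem is a real space form, which is not K\"ahler unless it is flat or two dimensional. G. Liu \cite{L1} showed that on K\"ahler manifolds the Bishop--Gromov inequality improves by a definite amount. This leaves the question whether, under a Ricci lower bound alone, the complex space form can serve as the model. For positive Ricci curvature, an example in \cite{L1} rules this out for the areas of geodesic spheres. We show that for the volumes of geodesic balls the answer is positive in complex dimension two.

Normalize $\mathbb{CP}^2$ to have holomorphic sectional curvature $4$. Then $Ric=6$, the diameter is $\frac\pi2$, and a ball of radius $R\le\frac\pi2$ has volume $\frac{\pi^2}{2}\sin^4R$.

\begin{theorem}\label{thm1}
Let $M$ be a complete K\"ahler manifold of complex dimension two with $Ric\ge 6$. Then for every $p\in M$ and every $0<R\le\frac\pi2$,
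\begin{equation}\label{main}
Vol(B_p(R))\le \frac{\pi^2}{2}\sin^4R .
\end{equation}
Equality holds if and only if $B_p(R)$ is holomorphically isometric to a ball of radius $R$ in $\mathbb{CP}^2$.
\end{theorem}

\begin{remark}
The two ends of the range of radii were known, in all dimensions. For real analytic metrics, Liu \cite{L2} proved the comparison for radii below a constant depending on $M$ and $p$. K. Zhang \cite{Z}, extending Fujita's theorem \cite{F} on K\"ahler--Einstein manifolds, proved the comparison for the total volume. In our setting it says $Vol(M)\le\frac{\pi^2}{2}$, with equality only for $\mathbb{CP}^2$. Recently Xiao and Zhou \cite{XZ} compared the balls of $\mathbb{CP}^m$ with domains swept out by a flow built from a Green function. As they observe, the volumes of these domains do not bound those of geodesic balls in general.
\end{remark}

\begin{remark}
For geodesic balls of arbitrary radius, the comparison was known under other curvature conditions. See Li and Wang \cite{LW} for the bisectional curvature, Nayatani \cite{N} and Ni and Zheng \cite{NZ} for mixed conditions, and Ge and S. Zhang \cite{GZ} for the holomorphic sectional curvature. Each of these conditions bounds $\nabla^2r(J\nabla r,J\nabla r)$ by its model value. Under a Ricci bound, even the pointwise Laplacian comparison with $\mathbb{CP}^2$ is false \cite{L2}.
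\end{remark}

We record two consequences.

\begin{cor}\label{cor1}
Let $M$ be as in theorem \ref{thm1}, $p\in M$ and $o\in\mathbb{CP}^2$. For every nonincreasing function $\psi\ge0$ on $[0,\infty)$,
$$\int_M\psi(d(p,\cdot))\le\int_{\mathbb{CP}^2}\psi(d(o,\cdot)).$$
\end{cor}

\begin{cor}\label{cor2}
Let $M$ be as in theorem \ref{thm1} and write $Vol(M)=\frac{\pi^2}{2}\sin^4R$ with $0<R\le\frac\pi2$. Then $\max_M d(p,\cdot)\ge R$ for every $p\in M$.
\end{cor}

The integrability of $J$ is not needed. Recall that $(M,g,J)$ is almost K\"ahler if $J$ is an orthogonal almost complex structure and $\omega=g(J\cdot,\cdot)$ is closed.

\begin{theorem}\label{thm2}
Inequality (\ref{main}) holds on every complete almost K\"ahler manifold of real dimension four with $Ric\ge6$. If equality holds for some $R<\frac\pi2$, then $B_p(R)$ is K\"ahler and is holomorphically isometric to a ball of radius $R$ in $\mathbb{CP}^2$.
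\end{theorem}

\begin{remark}
We do not settle the question in complex dimension $m\ge3$. The computations of section 3 are special to $m=2$.
\end{remark}

Let us describe the proof. As in \cite{L1} and \cite{M}, the K\"ahler condition enters through a divergence identity. If this identity is applied to the distance function, the cut locus contributes with an unfavorable sign. We therefore replace $r$ by a smaller function $\varphi$ which, roughly speaking, has two regimes. In the first, $|\nabla\varphi|=1$ and the mean curvature of the level sets stays above a threshold $H_0(\varphi)$. There we use the Riccati equation. In the second, $|\nabla\varphi|<1$ and $\varphi$ solves an elliptic equation. There we use a Bochner type formula. The main point is that the threshold and the weights can be chosen so that the two estimates fit together without loss on $\mathbb{CP}^2$. Gradient constraints of this kind come from elastic-plastic torsion, and we treat ours by penalization, following Evans \cite{E}.

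Section 2 contains the Bochner type formula. The weights and the threshold are constructed in section 3. Theorem \ref{thm1} and its corollaries are proved in section 4, and theorem \ref{thm2} in section 5. The last section explains why (\ref{main}) has no relative version on the full range of radii.

All manifolds are connected. We use real orthonormal frames, and $\Delta$ is the trace of the real Hessian. Symmetric $2$-tensors are identified with endomorphisms, $B_p(R)$ is the open ball, and $r=d(p,\cdot)$.

\section{\bf{A Bochner type formula on K\"ahler surfaces}}

Let $f$ be a smooth function on a K\"ahler surface. Put
$$X=\nabla f,\quad h=\nabla^2f,\quad h^J=-JhJ,\quad u=|X|^2,\quad \sigma=\frac1{1+u},\quad \Gamma(u)=2(1-u+\sigma),$$
and define
\begin{equation}\label{Wf}
W_f=(\Delta f)X-hX+\sigma h^JX+\Gamma(u)X .
\end{equation}
At a given point choose an orthonormal frame $e_1$, $e_2=Je_1$, $e_3$, $e_4=Je_3$ with $X=|X|e_1$. Write $\tau=h_{33}+h_{44}$, $\xi=(h_{13},h_{14})$ and $\tilde\xi=(h_{24},-h_{23})$. Let $h^\circ$ be the trace free part of the restriction of $h$ to the span of $e_3,e_4$.

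\begin{prop}\label{prop1}
Let $A_1=h_{11}+1+u$, $A_2=h_{22}+1-u$ and $A_3=\tau-2u$. Then
\begin{equation}\label{bochner}
\dv W_f=-4+(\Delta f-2u+2)^2-N-N_0-(1+\sigma)(Ric-6g)(X,X),
\end{equation}
where
\begin{align*}
N&=(1-\sigma^4)A_1^2+(A_2-\sigma^2A_1)^2+\tfrac12(1-\sigma)A_3^2,\\
N_0&\ge 2h_{12}^2+|h^\circ|^2+2(1-\sigma)(|\xi|^2+|\tilde\xi|^2).
\end{align*}
\end{prop}

\begin{proof}
The Bochner formula reads
\begin{equation}\label{b1}
\dv((\Delta f)X-hX)=(\Delta f)^2-|h|^2-Ric(X,X).
\end{equation}
The field $K=JX$ is divergence free, $\nabla K=Jh$ and $\nabla_KK=-h^JX$. Since $\dv\nabla_KK=\operatorname{tr}(\nabla K)^2+Ric(K,K)$, we get
\begin{equation}\label{b2}
\dv(h^JX)=\langle h,h^J\rangle-Ric(X,X).
\end{equation}
Write $L=\Delta f$. Using $\nabla u=2hX$,
\begin{align*}
\dv W_f={}&L^2-|h|^2+\sigma\langle h,h^J\rangle-2\sigma^2\langle hX,h^JX\rangle\\
&+\Gamma L+2u\Gamma'h_{11}-(1+\sigma)Ric(X,X),
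\end{align*}
where $\Gamma'=-2(1+\sigma^2)$. In our frame,
\begin{align*}
|h|^2&=h_{11}^2+h_{22}^2+\tfrac12\tau^2+2h_{12}^2+2|\xi|^2+2|\tilde\xi|^2+|h^\circ|^2,\\
\langle h,h^J\rangle&=2h_{11}h_{22}+\tfrac12\tau^2-2h_{12}^2+4\xi\cdot\tilde\xi-|h^\circ|^2,\\
\langle hX,h^JX\rangle&=u(h_{11}h_{22}-h_{12}^2+\xi\cdot\tilde\xi).
\end{align*}
As $u\sigma=1-\sigma$, this gives $\dv W_f=I-N_0-(1+\sigma)(Ric-6g)(X,X)$ with
\begin{equation}\label{diag}
I=L^2-h_{11}^2-h_{22}^2+2\sigma^2h_{11}h_{22}-\tfrac12(1-\sigma)\tau^2+\Gamma L+2u\Gamma'h_{11}-6u(1+\sigma),
\end{equation}
$$N_0=2(1+\sigma^2)h_{12}^2+(1+\sigma)|h^\circ|^2+2|\xi|^2+2|\tilde\xi|^2-2\sigma(1+\sigma)\xi\cdot\tilde\xi .$$
The lower bound for $N_0$ follows from $\sigma(1+\sigma)\le2\sigma$.

Regard $I$ as a quadratic polynomial in $(h_{11},h_{22},\tau)$, with $L=h_{11}+h_{22}+\tau$. At the point $(-1-u,\,u-1,\,2u)$ we have $2L+\Gamma=2u(1-\sigma)$. Substitution shows that the three partial derivatives of $I$ vanish there and that $I=-4$. Expanding about this point, $I=-4+(A_1+A_2+A_3)^2-N$. This is (\ref{bochner}).
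\end{proof}

\begin{remark}
The difference of (\ref{b1}) and (\ref{b2}) is the identity behind the Bochner type formula of \cite{L1}. When $\Delta f=2u-2$, as for $f=\log\sin r$ on $\mathbb{CP}^2$, the field $W_f$ and formula (\ref{bochner}) are, up to normalization, those of Xiao and Zhou \cite[Proposition 3.2]{XZ}. We need the formula for functions which do not solve this equation.
\end{remark}

\section{\bf{Comparison functions}}

This section deals only with functions of real variables. Fix $0<R<\frac\pi2$. For $0<t<R$ put
$$s=\cot t,\qquad \theta=\frac{\tan t}{\tan R},\qquad \bar a=s-\frac1s,\qquad \bar H=3s-\frac1s .$$
The sphere of radius $t$ in $\mathbb{CP}^2$ has principal curvatures $\bar a,s,s$ and mean curvature $\bar H$. Let
$$\Pi=(1-\theta)^3(1+\tfrac\theta3)=1-\tfrac83\theta+2\theta^2-\tfrac13\theta^4,\qquad \Xi=1-\tfrac43\theta+\tfrac13\theta^4,$$
$$Q=\Pi\sin^4R\cos^2t,\qquad P=\Xi\sin^4R\cot^2t,\qquad G=\frac{\sin^4R-\sin^4t}{\sin^3t\cos t},\qquad \gamma=\frac{sQ}{2}.$$
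Note that $s'=-(1+s^2)$, $\theta'=(s+\frac1s)\theta$ and $\sin^{-2}R=1+s^2\theta^2$. In particular $G=s(1-\theta^2)(2+s^2+s^2\theta^2)\sin^4R$. Differentiating, we find
\begin{equation}\label{ode}
\begin{aligned}
&G'+\bar HG=-4,\\
&P'+(s-\tfrac1s)P+(s+\tfrac1s)Q+G=0,\\
&Q'-2sQ+\tfrac2sP=0 .
\end{aligned}
\end{equation}
We also set
\begin{equation}\label{rho}
\rho=\frac\Xi\Pi-1=\frac{2\theta(2+\theta)}{(1-\theta)(3+\theta)},\qquad \Omega=(1+s^2)\rho,\qquad\text{so that}\quad \frac PQ=1+s^2+\Omega .
\end{equation}
Finally define
$$q=\sqrt{\frac{Q}{1-Q}},\qquad \eta=\frac{P-q^2}{2\gamma},\qquad H_0=\bar H-\eta .$$
Since $0<Q<\sin^4R\cos^2t$, the function $q$ is bounded on $(0,R)$ and $0<q<s$. By (\ref{rho}),
\begin{equation}\label{eta}
s\eta=s^2-q^2+\Omega>0 .
\end{equation}

For a function $\Phi$ of three variables $(t,H,a)$, write $b=H-a$ and
$$\D\Phi=\Phi_t+H\Phi-(a^2+\tfrac12b^2+6)\Phi_H+(\tfrac12b^2-aH-6)\Phi_a .$$
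Later $H$ will be the mean curvature of a level set, and $a$ its second fundamental form in the direction $J\nabla\varphi$. Put $y=H-\bar H$, $\alpha=a-\bar a$, and from now on let
$$\Phi=G+Py+Q\alpha+\gamma y^2 .$$

\begin{lemma}\label{lem1}
We have
\begin{equation}\label{DPhi}
\D\Phi+4=-(Q-\gamma y)y^2+2Qy\alpha-(P+2\gamma y)\alpha^2-\tfrac12(P-Q+2\gamma y)(y-\alpha)^2 .
\end{equation}
Moreover, there is a positive continuous function $c_1$ on $(0,R)$ such that
$$\D\Phi\le-4-c_1(t)(y^2+\alpha^2)\qquad\text{whenever } H_0(t)\le H\le3\cot t .$$
\end{lemma}

\begin{proof}
The operator $\D-H$ is a derivation, and
\begin{align*}
(\D-H)y&=-2sy+\tfrac2s\alpha-\alpha^2-\tfrac12(y-\alpha)^2,\\
\D\alpha&=(s+\tfrac1s)y-2s\alpha+\tfrac12(y-\alpha)^2 .
\end{align*}
By (\ref{ode}), the constant term of $\D\Phi$ is $-4$, the terms linear in $y,\alpha$ cancel, and $P+\gamma'+(\bar H-4s)\gamma=-Q$. This gives (\ref{DPhi}).

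The condition on $H$ says that $z=2\gamma y$ lies in $[q^2-P,\,Q]$. On this interval $P+z\ge q^2>Q$, so the last term of (\ref{DPhi}) is nonpositive. The concave function $(Q-\frac z2)(P+z)$ is at least $Qq^2$ at the left endpoint and equals $\frac12Q(P+Q)$ at the right endpoint. Hence it exceeds $Q^2$ on the whole interval. So the quadratic form $(Q-\frac z2)y^2-2Qy\alpha+(P+z)\alpha^2$ is positive definite, uniformly in $z$.
\end{proof}

Completing the square in $y$, we can write
\begin{equation}\label{split}
\Phi=\Psi+\gamma(H-H_0)^2,\qquad \Psi=q^2H+Qa+q\Gamma(q^2)+q\zeta,
\end{equation}
where $\zeta=\zeta(t)$ is defined by
\begin{equation}\label{zeta}
q\zeta=G-q^2\bar H-Q\bar a-q\Gamma(q^2)-\gamma\eta^2 .
\end{equation}
The function $\Psi$ is related to proposition \ref{prop1} by the substitution
\begin{equation}\label{subst}
u=q^2,\qquad h_{11}=q',\qquad h_{22}=qa,\qquad \tau=qb,\qquad L=q'+qH .
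\end{equation}
Under this substitution $Q=u\sigma=1-\sigma$ and $Q'=2\sigma^2qq'$. Both $\D(\Psi-q\zeta)$ and the polynomial $I$ of (\ref{diag}) are then equal to
$$2qq'H+Q'a+q'(\Gamma+2u\Gamma')+uH^2+q\Gamma H-u(a^2+\tfrac12b^2+6)+Q(\tfrac12b^2-6).$$
Therefore
\begin{equation}\label{DPsi}
\D\Psi=-4+(L-2q^2+2)^2+\zeta L+q\zeta'-N .
\end{equation}
The next lemma says that at the threshold $H=H_0$, the inequality $\D\Psi\le-4$ survives when the good term $N$ is thrown away.

\begin{lemma}\label{lem2}
Let $L_0=q'+qH_0$ and $E=(L_0-2q^2+2)^2+\zeta L_0+q\zeta'$. Then $E<0$ and $\zeta>0$ on $(0,R)$.
\end{lemma}

\begin{proof}
Put $\lambda=q/s\in(0,1)$ and $\nu=1-\lambda(1+\Omega)$.

\begin{claim}\label{cl1}
$0\le\nu\le\frac12\Omega$.
\end{claim}
\begin{proof}
It suffices to show $(1+\Omega)^2\le\lambda^{-2}\le(1+\Omega)^3$, for then
$$1\ge\lambda(1+\Omega)\ge(1+\Omega)^{-1/2}\ge1-\tfrac12\Omega .$$
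By the definition of $q$, we have $\lambda^{-2}=1+(1+s^2)\big(\Pi^{-1}(1+s^2\theta^2)^2-1\big)$. So the two inequalities are equivalent to
$$(1+\rho)^2+s^2\rho^2\le\frac{1+2s^2\theta^2+s^4\theta^4}{\Pi}\le(1+\rho)^3+s^2\rho^2(3+2\rho)+s^4\rho^3 .$$
We compare the coefficients of the powers of $s$. For the first inequality,
\begin{align*}
\Pi(1+\rho)^2&=\frac{9+3\theta-2\theta^2-6\theta^3-3\theta^4-\theta^5}{9+3\theta}\le1,\\
\Pi\rho^2&=\frac{4\theta^2(4-3\theta^2-\theta^3)}{9+3\theta}\le2\theta^2 .
\end{align*}
For the second, $\Pi\ge(1-\theta)^3$ and $\rho\ge\frac\theta{1-\theta}$ give $\Pi(1+\rho)^3\ge1$, $\Pi\rho^2(1+\rho)\ge\theta^2$ and $\Pi\rho^3\ge\theta^3\ge\theta^4$.
\end{proof}

At $H=H_0$ we have $\D\Phi=\D\Psi$. Thus (\ref{DPsi}) gives $E=\D\Phi+4+N$ for every value of $a$. We evaluate at $y=-\eta$, $\alpha=-\sigma\eta$, with the notation (\ref{subst}). Here $y-\alpha=-Q\eta$, $P+2\gamma y=u$ and $u-Q=uQ$. By (\ref{DPhi}),
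$$\D\Phi+4=-Q^2\eta^2-\tfrac12sQ\eta^3-\tfrac12uQ^3\eta^2 .$$
The last equation of (\ref{ode}), combined with (\ref{rho}) and with $P=u+sQ\eta$ respectively, gives
$$q'=-(1+u)\lambda(1+\Omega),\qquad \sigma^2q'=q(s\sigma-\tfrac1s-\sigma\eta).$$
Writing $d=s-q$, we deduce
$$A_1=(1+u)\nu,\qquad A_2-\sigma^2A_1=qQd,\qquad A_3=q(2d-Q\eta).$$
Since $1-\sigma^4\le Q(1+\sigma)^2$ and $(1+\sigma)(1+u)=2+u$, it follows that
$$\frac EQ\le(2+u)^2\nu^2+u(2+Q)d^2-2uQd\eta-Q\eta^2-\tfrac12s\eta^3 .$$
Now set
$$x=\frac dq,\qquad \mu=\frac ds=\frac x{1+x},\qquad j=\lambda\Omega=\frac\Omega{1+x}.$$
Then $\nu=\mu-j$, and (\ref{eta}) becomes $q\eta=ux+(u\mu+j)$. Using $Q+\sigma=1$, the last inequality takes the form
\begin{equation}\label{Ebound}
\frac EQ\le(2+u)^2\nu^2+u^2x^2-2ux(u\mu+j)-\sigma(u\mu+j)^2-\frac{1+x}{2u}\big(u(x+\mu)+j\big)^3 .
\end{equation}
We have $x-\mu=x\mu$, $xj=\mu\Omega$ and $(1+x)(x+\mu)=x^2+2x$. Also $\mu\ge j$ by claim \ref{cl1}. Hence
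\begin{align*}
u^2x^2-2ux(u\mu+j)&=u^2x^2\mu^2-u^2\mu^2-2u\mu\Omega,\\
\sigma(u\mu+j)^2&\ge j^2,\\
\frac{1+x}{2u}\big(u(x+\mu)+j\big)^3&\ge\frac{x^2+2x}{2}\big(u^2(x+\mu)^2+3j^2\big)>u^2x^2\mu^2+(x^2+2x)j^2 .
\end{align*}
Inserting these in (\ref{Ebound}) and using $(1+x)j=\Omega$, we obtain
$$\frac EQ<(u\nu+2\nu)^2-(u\mu+\Omega)^2 .$$
The right side is nonpositive, because $0\le\nu\le\mu$ and $2\nu\le\Omega$. So $E<0$.

In particular $(q\zeta)'+H_0q\zeta=\zeta L_0+q\zeta'<0$. Thus $\zeta$ is positive on $(0,R)$ if it is positive near $R$. As $t\to R$, (\ref{ode}) gives $G\sim4(R-t)$, $P\sim2(R-t)^2$ and $\gamma\sim\frac23(R-t)^3$. So $q=O((R-t)^{3/2})$ and $\gamma\eta^2\sim\frac32(R-t)$. By (\ref{zeta}), $q\zeta\sim\frac52(R-t)$, which is positive.
\end{proof}

\section{\bf{Volume comparison}}

We first deduce the corollaries from theorem \ref{thm1}.

\medskip
\noindent\emph{Proof of corollary \ref{cor1}:}
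By theorem \ref{thm1} for $R\le\frac\pi2$, and by Zhang's bound $Vol(M)\le\frac{\pi^2}2$ for $R>\frac\pi2$, we have $Vol(B_p(R))\le Vol(B_o(R))$ for all $R$. Apply this to the superlevel sets of $\psi$ and integrate. \qed

\medskip
\noindent\emph{Proof of corollary \ref{cor2}:}
Otherwise $M=B_p(R')$ for some $R'<R$, which contradicts (\ref{main}). \qed

\medskip
\noindent\emph{Proof of theorem \ref{thm1}:}
By Myers' theorem $M$ is compact. The inequality for $R=\frac\pi2$ follows by letting $R$ increase to $\frac\pi2$. Equality at that radius gives $Vol(M)\ge\frac{\pi^2}2$, so $M=\mathbb{CP}^2$ by \cite{Z}. Hence we assume $R<\frac\pi2$ and use the functions of section 3.

Fix $0<\delta<\frac R2<R_1<R_2<R$, with $\delta$ less than the injectivity radius at $p$, and let $M_\delta=M\setminus B_p(\delta)$. Choose a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,R_1]$ and $\chi=0$ on $[R_2,\infty)$. For $\epsilon>0$ define
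$$\F(t,v)=\begin{cases} vH_0(t)-\dfrac{2\chi(t)}{q(t)}(1-v), & 0\le v\le1,\\[2mm] H_0(t)+\dfrac{v-1}{\epsilon}, & v\ge1.\end{cases}$$
Put $\Lambda(t)=3\cot t-H_0(t)=\eta+\tan t>0$. Below, $C$ denotes constants which may depend on all the data except $\epsilon$.

\begin{prop}\label{prop2}
For sufficiently small $\epsilon$ there is a function $\varphi$, belonging to $W^{3,l}(M_\delta)$ for every $l<\infty$, such that
\begin{equation}\label{pde}
\Delta\varphi=\F(\varphi,|\nabla\varphi|^2)\ \text{ in }M_\delta,\qquad \varphi=\delta\ \text{ on }\partial B_p(\delta),
\end{equation}
\begin{equation}\label{bounds}
\max(\delta,c_0r)\le\varphi\le\min\big(R_2,(1+C\epsilon)r\big),\qquad |\nabla\varphi|^2\le1+\epsilon\Lambda(\varphi).
\end{equation}
The constant $c_0>0$ depends only on $M$, $p$ and $R$.
\end{prop}

\begin{proof}
We begin with the barriers. Let $\psi$ solve $\psi'=\sqrt{1+\epsilon\Lambda(\psi)}$, $\psi(\delta)=\delta$, until it reaches the value $R_2$, and extend it by this constant. Put $\varphi_+=\psi(r)$. Where $\psi<R_2$ we have
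$$\F(\psi,\psi'^2)=3\cot\psi=3\cot r+O(\epsilon),$$
while the Riemannian Laplacian comparison gives $\Delta\varphi_+\le3\sqrt2\cot(\sqrt2r)+O(\epsilon)$. Now $\sqrt2\cot(\sqrt2r)<\cot r$ on $[\delta,R_2]$, the corner of $\psi$ is concave, and $\F(R_2,0)=0$. So for small $\epsilon$, the inequality $\Delta\varphi_+\le\F(\varphi_+,|\nabla\varphi_+|^2)$ holds weakly on $M_\delta$.

Next choose $\tilde r$ smooth on $M\setminus\{p\}$, equal to $r$ near $p$, with $\frac r2\le\tilde r\le2r$. Let $c_0$ be so small that $\varphi_0=2c_0\tilde r$ satisfies $\varphi_0\le\min(r,\frac R2)$ and $|\nabla\varphi_0|^2\le\frac12$. As $H_0(t)\le3/t$,
$$\Delta\varphi_0-\F(\varphi_0,|\nabla\varphi_0|^2)\ge2c_0\Big(\Delta\tilde r-\frac{3|\nabla\tilde r|^2}{\tilde r}\Big)+\frac1{\sup q}.$$
The expression in parentheses is bounded, so the right side is positive after decreasing $c_0$. Also $\F(\delta,0)<0$. Hence $\varphi_-=\max(\delta,\varphi_0)$ is a weak subsolution. We have $\varphi_-\le\varphi_+$, and both equal $\delta$ on $\partial B_p(\delta)$.

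A solution between the barriers is obtained as in \cite{DH}. For $n\ge2$ let $\F_n(t,v)=\F(t,\min(v,n))$, and let $T\varphi=\min(\max(\varphi,\varphi_-),\varphi_+)$. The function $\F_n$ is bounded and Lipschitz on $[\delta,R_2]\times[0,\infty)$, and $T$ is continuous on $W^{1,2}(M_\delta)$. Schauder's fixed point theorem gives a solution of
$$\Delta\varphi=\F_n(T\varphi,|\nabla T\varphi|^2),\qquad \varphi|_{\partial B_p(\delta)}=\delta .$$
Testing with the positive parts of $\varphi-\varphi_+$ and $\varphi_--\varphi$ shows that $\varphi_-\le\varphi\le\varphi_+$. So $T\varphi=\varphi$. By elliptic regularity $\varphi\in C^{2,1/2}(M_\delta)$. The right side of the equation is then Lipschitz, and $\varphi\in W^{3,l}$ for all $l$.

Recall the gradient estimate for equations of quadratic growth (\cite[Chapter 4]{LU}, see also \cite{AC}): if $\varphi$ is constant on the boundary, $|\varphi|\le K$ and $|\Delta\varphi|\le K(1+|\nabla\varphi|^2)$, then $|\nabla\varphi|$ is bounded in terms of $K$ and the domain. For fixed $\epsilon$ this applies with $K$ independent of $n$. Thus $\varphi$ solves (\ref{pde}) when $n$ is large.

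It remains to prove the gradient bound in (\ref{bounds}). Let $v=|\nabla\varphi|^2$. On $\partial B_p(\delta)$ the bound follows from $\delta\le\varphi\le\varphi_+$. Suppose $v-1-\epsilon\Lambda(\varphi)$ has a positive maximum at an interior point. Near this point $v>1$, so $\varphi$ is smooth. At the point, with $e_1=\nabla\varphi/|\nabla\varphi|$,
$$\Delta\varphi>3\cot\varphi,\qquad \varphi_{11}=\tfrac\epsilon2\Lambda',\qquad \Delta v\le\epsilon(\Lambda'\Delta\varphi+\Lambda''v),$$
$$\nabla\Delta\varphi=(H_0'+\Lambda')\nabla\varphi=-3(1+\cot^2\varphi)\nabla\varphi .$$
The Bochner formula gives $\frac12\Delta v\ge\frac13(\Delta\varphi-\varphi_{11})^2+(3-3\cot^2\varphi)v$. Since $v=1+\epsilon(\Delta\varphi-H_0)$, we obtain
$$\tfrac13(\Delta\varphi)^2-3\cot^2\varphi+3\le C\epsilon(1+\Delta\varphi).$$
For small $\epsilon$ this is incompatible with $\Delta\varphi>3\cot\varphi>0$.
\end{proof}

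With $\varphi$ as in proposition \ref{prop2}, set
$$v=|\nabla\varphi|^2,\qquad \beta=\frac{\max(v-1,0)}{\epsilon},\qquad f=\int_0^\varphi q(t)\,dt,$$
and define
\begin{equation}\label{W}
W=W_f+\zeta(\varphi)\nabla f+\gamma(\varphi)\big(\beta^2\nabla\varphi-\beta\nabla v\big).
\end{equation}
This field belongs to $W^{1,l}(M_\delta)$ for all $l$, and (\ref{bochner}) holds almost everywhere by approximation. Functions of $t$ are evaluated at $t=\varphi$ in what follows.

To keep track of the equality case, introduce the tensor
$$S_\varphi=\cot\varphi\,(g-d\varphi\otimes d\varphi)-\tan\varphi\,(d\varphi\circ J)\otimes(d\varphi\circ J).$$
On $\mathbb{CP}^2$ one has $\nabla^2r=S_r$. Let $\mathcal E=1$ where $v\le1$, and $\mathcal E=|\nabla^2\varphi-S_\varphi|^2$ where $v>1$.

\begin{claim}\label{cl2}
There is a positive continuous function $c$ on $(0,R)$, depending only on $R$, such that for small $\epsilon$,
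$$\dv W\le-\chi(\varphi)\big(4+c(\varphi)\mathcal E\big)+C\epsilon\qquad\text{almost everywhere in }M_\delta .$$
\end{claim}

\begin{proof}
Here $u=q^2v$ and $h=q\nabla^2\varphi+q'd\varphi\otimes d\varphi$. Proposition \ref{prop1} gives
\begin{equation}\label{first}
\dv(W_f+\zeta\nabla f)\le-4+(\Delta f-2q^2v+2)^2+\zeta\Delta f+q\zeta'v-N-N_0 .
\end{equation}

Consider first the set $\{v\le1\}$. The last term of (\ref{W}) vanishes on this set, and so does its divergence almost everywhere. By (\ref{pde}),
$$\Delta f=vL_0-2\chi(1-v).$$
Drop $N$ and $N_0$ from (\ref{first}). For fixed $t$, what remains is a convex function of $v\in[0,1]$. Its value at $v=1$ is $-4+E$. Its value at $v=0$ is
$$-4+4(1-\chi)^2-2\chi\zeta\le-\chi(4+2\zeta).$$
Hence $\dv W\le-\chi\big(4+\min(-E,2\zeta)\big)$, and the minimum is positive by lemma \ref{lem2}.

Now consider the open set $\{v>1\}$. There $\varphi$ is smooth, $\Delta\varphi=H_0+\beta$ and $\nabla\beta=\nabla v/\epsilon$. The Bochner formula reads
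$$\tfrac12\Delta v=|\nabla^2\varphi|^2+Ric(\nabla\varphi,\nabla\varphi)+H_0'v+\langle\nabla\beta,\nabla\varphi\rangle .$$
Write $\ell=\varphi_{11}$ in the frame of section 2. In the divergence of the last term of (\ref{W}), the terms $\pm2\gamma\beta\langle\nabla\beta,\nabla\varphi\rangle$ cancel. Using $|\nabla v|^2\ge4\ell^2$, we find
\begin{equation}\label{second}
\begin{aligned}
\dv\big(\gamma(\beta^2\nabla\varphi-\beta\nabla v)\big)\le{}&\gamma'\beta v(\beta-2\ell)+\gamma\beta^2\Delta\varphi\\
&-2\gamma\beta\big(|\nabla^2\varphi|^2+6v+H_0'v\big)-\frac{4\gamma}{\epsilon}\ell^2 .
\end{aligned}
\end{equation}
Put $H=\Delta\varphi$ and $a=\varphi_{22}$. Then $\beta=H-H_0$, $\varphi_{33}+\varphi_{44}=H-a-\ell$, and
$$|\nabla^2\varphi|^2\ge a^2+\tfrac12(H-a-\ell)^2 .$$
Adding (\ref{first}) and (\ref{second}), we arrive at
$$\dv W\le\Theta(t,v,H;\ell,a)-N_0-\frac{4\gamma}\epsilon\ell^2 .$$
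Here $\Theta$ is a quadratic polynomial in $(\ell,a)$ whose coefficients are smooth functions of $(t,v,H)$, independent of $\epsilon$. When $v=1$ and $\ell=0$, the entries of $h$ are those in (\ref{subst}). So (\ref{first}) contributes $\D\Psi$ by (\ref{DPsi}), while (\ref{second}) contributes $\D(\gamma(H-H_0)^2)$. By (\ref{split}),
$$\Theta(t,1,H;0,a)=\D\Phi(t,H,a).$$
By (\ref{bounds}), $t\in[\delta,R_2]$, $H_0\le H\le3\cot t$ and $v-1\le C\epsilon$. Therefore, for small $\epsilon$,
$$\Theta-\D\Phi\le C\epsilon(1+\alpha^2)+C|\ell|(1+|\alpha|+|\ell|)\le C\epsilon(1+\alpha^2)+\frac\gamma\epsilon\ell^2 .$$
Lemma \ref{lem1} now yields, again for small $\epsilon$,
$$\dv W\le-4+C\epsilon-\tfrac12c_1(y^2+\alpha^2)-\ell^2-N_0 .$$
The quantities $y,\alpha,\ell$ control $\varphi_{11}$, $\varphi_{22}-\bar a$ and $\varphi_{33}+\varphi_{44}-2s$. Since $1-\sigma\ge Q$, the term $N_0$ controls the other components of $\nabla^2\varphi$, with a constant depending continuously on $t$. Finally $S_\varphi=\operatorname{diag}(0,\bar a,s,s)+O(\epsilon)$. This proves the claim.
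\end{proof}

\begin{claim}\label{cl3}
There is a constant $C_0$, depending only on $M$, $p$ and $R$, such that for small $\delta$,
$$\limsup_{\epsilon\to0}\int_{\partial B_p(\delta)}\langle W,\nabla r\rangle\le2\pi^2\sin^4R+C_0\delta^2 .$$
\end{claim}

\begin{proof}
In this proof the implied constants depend only on $M$, $p$ and $R$. On $\partial B_p(\delta)$ we have $\nabla\varphi=w\nabla r$ with $0\le w\le1+C\epsilon$, and the tangential part of $\nabla^2\varphi$ is $w\nabla^2r$. Since $q$ is bounded on $(0,R)$, so is $u=q^2w^2$. Thus
$$\langle W_f,\nabla r\rangle=u\Delta r+\sigma u\nabla^2r(J\nabla r,J\nabla r)+\Gamma(u)\sqrt u=O(\delta^{-1}).$$
The second term of (\ref{W}) contributes $wq\zeta$, and $q\zeta>0$. The third term vanishes unless $w>1$. In that case $\varphi_{11}=H_0+\beta-w\Delta r$, and it contributes
$$\gamma w(\beta^2-2\beta\varphi_{11})=\gamma w\big(2\beta(w\Delta r-H_0)-\beta^2\big)\le\gamma w(w\Delta r-H_0)^2 .$$
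Hence, uniformly on $\partial B_p(\delta)$,
$$\limsup_{\epsilon\to0}\langle W,\nabla r\rangle\le q\zeta+\gamma(\Delta r-H_0)^2+O(\delta^{-1}).$$
At $t=\delta$ we have $\Delta r-H_0=\eta+O(\delta)$, $\gamma=O(\delta^{-1})$ and $\gamma\eta=O(\delta^{-2})$. By (\ref{zeta}), the right side equals $G(\delta)+O(\delta^{-1})=\delta^{-3}\sin^4R+O(\delta^{-1})$. The area of $\partial B_p(\delta)$ is $2\pi^2\delta^3(1+O(\delta^2))$, and the claim follows.
\end{proof}

Take sequences $\delta_i\to0$ and $R_{1,i}<R_{2,i}$ tending to $R$, and for each $i$ take $\epsilon_i$ sufficiently small. Proposition \ref{prop2} gives functions $\varphi_i$ on $M_{\delta_i}$ with
\begin{equation}\label{seq}
c_0r\le\varphi_i\le(1+o(1))r,\qquad |\nabla\varphi_i|\le1+o(1).
\end{equation}
Let $U_i=\{\varphi_i\le R_{1,i}\}$. The outward normal of $M_{\delta_i}$ is $-\nabla r$. So the divergence theorem and claims \ref{cl2} and \ref{cl3} give
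\begin{equation}\label{final}
4Vol(U_i)+\int_{U_i}c(\varphi_i)\mathcal E_i\le2\pi^2\sin^4R+o(1).
\end{equation}
By (\ref{seq}), each compact subset of $B_p(R)\setminus\{p\}$ lies in $U_i$ for large $i$. This proves (\ref{main}).

Suppose now that equality holds in (\ref{main}). Then the integral in (\ref{final}) tends to zero. After passing to a subsequence, $\varphi_i$ converges locally uniformly on $M\setminus\{p\}$ to a function $\varphi$ with $c_0r\le\varphi\le r$. Let $U=\{0<\varphi<R\}$, which contains $B_p(R)\setminus\{p\}$.

On compact subsets of $U$, the functions $\Delta\varphi_i$ are uniformly bounded by (\ref{pde}) and (\ref{bounds}). So the convergence is in $C^1_{loc}(U)$ and weakly in $W^{2,2}_{loc}(U)$. Also $\mathcal E_i\to0$ in $L^1_{loc}(U)$. Hence, locally in $U$, the measure of $\{|\nabla\varphi_i|\le1\}$ tends to zero and $\nabla^2\varphi_i-S_{\varphi_i}\to0$ in $L^1$. We conclude that
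$$|\nabla\varphi|=1,\qquad \nabla^2\varphi=S_\varphi\qquad\text{in }U .$$
In particular $\varphi$ is smooth in $U$. As $\varphi\ge c_0r$, the integral curve of $-\nabla\varphi$ from $z\in U$ tends to $p$ and has length $\varphi(z)$. Thus $\varphi=r$ in $U$.

So $r$ is smooth on $B_p(R)\setminus\{p\}$ with $\nabla^2r=S_r$, and every geodesic from $p$ minimizes up to length $R$. Along such a geodesic $J\nabla r$ is parallel, and a normal Jacobi field $Y$ vanishing at $p$ satisfies $Y'=S_rY$. Therefore $Y$ is a combination of $\sin r\cos r\,J\nabla r$ and of $\sin r$ times parallel fields orthogonal to $\nabla r$ and $J\nabla r$, exactly as on $\mathbb{CP}^2$. A unitary identification of the tangent spaces at the centers now induces an isometry of the balls through the exponential maps. It preserves $J$, because $J$ is parallel along radial geodesics. The converse is clear, and theorem \ref{thm1} is proved. \qed

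\section{\bf{Almost K\"ahler manifolds}}

\noindent\emph{Proof of theorem \ref{thm2}:}
The proof of (\ref{main}) used the K\"ahler condition only through (\ref{b2}). We derive a substitute for this identity, with the notation of section 2. Orient $M$ by $\omega^2$ and let $\vartheta=\iota_X\omega$. Since $d\omega=0$, the form $d\vartheta$ is the Lie derivative of $\omega$ along $X$. It corresponds to the skew endomorphism $J(h+h^J)+\nabla_XJ$, whose self-dual and anti-self-dual parts are
$$\tfrac12(\Delta f)J+\nabla_XJ\qquad\text{and}\qquad J(h+h^J-\tfrac12\Delta f).$$
It follows that $\vartheta\wedge d\vartheta$ is the contraction of the volume form with the field
$$(\Delta f-h-h^J)X-(\nabla_XJ)JX .$$
As $d(\vartheta\wedge d\vartheta)=d\vartheta\wedge d\vartheta$, the divergence of this field is
$$(\Delta f)^2-|h|^2-\langle h,h^J\rangle+\tfrac12|\nabla_XJ|^2 .$$
Subtracting from (\ref{b1}), we get
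\begin{equation}\label{b3}
\dv\big(h^JX+(\nabla_XJ)JX\big)=\langle h,h^J\rangle-Ric(X,X)-\tfrac12|\nabla_XJ|^2 .
\end{equation}

Now add $\sigma(\nabla_XJ)JX$ to the field $W_f$. Let $Z=(\nabla_XJ)e_2$. The endomorphism $\nabla_XJ$ is skew and anticommutes with $J$. So $Z$ lies in the span of $e_3,e_4$, and $|\nabla_XJ|^2=4|Z|^2$. By (\ref{b3}), the right side of (\ref{bochner}) acquires the additional term
$$-2\sigma|Z|^2-2\sigma(1-\sigma)\xi\cdot Z\le-\sigma|Z|^2+\sigma(1-\sigma)^2|\xi|^2\le-\sigma|Z|^2+\tfrac12N_0 .$$
Thus claim \ref{cl2} remains true, with a smaller function $c$ and with the extra term $-\sigma|Z|^2$ on the right side. The added field is orthogonal to $X$, so claim \ref{cl3} is unchanged. This proves (\ref{main}) for $R<\frac\pi2$, and then for $R=\frac\pi2$ by continuity.

If equality holds and $R<\frac\pi2$, we obtain as before that $\varphi_i\to r$ in $C^1_{loc}(B_p(R)\setminus\{p\})$ and that $\nabla^2r=S_r$. The integral of the extra term also tends to zero, so $\nabla_{\nabla r}J=0$. These are the only facts used in the last paragraph of section 4. Hence there is an isometry from $B_p(R)$ onto the model ball which preserves $J$. \qed

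\section{\bf{An example}}

We use the example of \cite[section 5]{L1} to show that theorem \ref{thm1} cannot be strengthened to a comparison of areas, or to the monotonicity of the volume ratio, on the whole interval $(0,\frac\pi2)$.

Let $M=\mathbb{CP}^1\times\mathbb{CP}^1$, where each factor has Gauss curvature $6$. Then $Ric=6$ and the diameter is $\pi/\sqrt3>\frac\pi2$. The area $A(t)$ of $\partial B_p(t)$ is the integral of $\frac{2\pi^2}{3}\sin(\sqrt6t_1)\sin(\sqrt6t_2)$ over the arc
$$t_1^2+t_2^2=t^2,\qquad 0<t_1,t_2<\pi/\sqrt6 .$$
It is continuous and positive at $t=\frac\pi2$, where the model area $2\pi^2\sin^3t\cos t$ vanishes. Hence for $t$ slightly less than $\frac\pi2$, the area $A(t)$ exceeds the model area and $Vol(B_p(t))/\sin^4t$ is strictly increasing.

\end{document}
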